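\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathsf e}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Universal bounds for diffusions with a source]{Universal bounds for nonlinear diffusions with a source:\\ beyond the Bakry--\'Emery exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Porous medium equation; fast diffusion; Liouville theorem; blow-up rate; carr\'e du champ; nonlinear flows; Ricci curvature}

\begin{document}

\begin{abstract}
We prove that the porous medium equation $u_t=\Delta u^m+u^p$ has no nontrivial nonnegative solution on $\R^d\times\R$ if $p/m>1$ is Sobolev subcritical. No symmetry is assumed and the upper bound on $p$ is optimal. Blow-up is of type~I, with a universal constant, for the Cauchy problem and for the Dirichlet problem in any smooth bounded domain. The underlying local estimate holds on manifolds with a lower Ricci bound and also covers the heat equation and fast diffusions. The proof combines a \emph{carr\'e du champ} computation along a nonlinear flow of slowly varying exponent with a covering argument. It uses no monotonicity formula.
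\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

On a complete connected Riemannian manifold $(M,g)$ of dimension $d\ge1$, without boundary, let us consider the nonnegative solutions of
\begin{equation}\label{Eqn}
\frac{\partial u}{\partial t}=\Delta u^m+u^p\,,
\end{equation}
where the exponents are such that
\begin{equation}\label{Range}
m\ge\frac13\quad\mbox{and}\quad\max\{1,m\}<p<m\,p_S\,,\quad p_S:=\frac{d+2}{d-2}\,.
\end{equation}
We set $p_S=\infty$ if $d\le2$. If $d\ge4$, the first condition follows from the second one. Two examples indicate what can be expected. The function $((p-1)(T-t))^{-1/(p-1)}$ is a solution, and a blow-up which is not faster than this one is said to be of \emph{type~I}. On the other hand, if $M=\R^d$ and $p\ge m\,p_S$, there are positive stationary solutions. The \emph{Liouville problem} is to decide whether, below $m\,p_S$, a nontrivial solution can exist for all $t\in\R$.

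For $m=1$ and $M=\R^d$, M.-F.~Bidaut-V\'eron \cite{BV} showed by the \emph{carr\'e du champ} method that there is none if
\begin{equation}\label{BE}
p+1<2^\#:=\frac{2\,d^2+1}{(d-1)^2}\,.
\end{equation}
This is the exponent of D.~Bakry and M.~\'Emery \cite{BE}. The whole subcritical range was reached by P.~Quittner \cite{Q} with the weighted energy of Y.~Giga and R.~Kohn \cite{GK}. No such monotone quantity is known for general $m$, nor under a mere lower bound on the Ricci curvature. For $m>1$, Ph.~Souplet \cite{So} solved the problem for bounded radial solutions, and K.~Ammar and Ph.~Souplet \cite{AS} dealt with nonradial ones in a smaller range of $p$. To our knowledge, the general case has remained open, even on $\R^d$, and so has the question of the blow-up rate. Our main result answers both questions in the range~\eqref{Range}.

We start from an idea of J.~Dolbeault, M.J.~Esteban and M.~Loss \cite{DEL}. They proved that, on the sphere, $2^\#$ is a true obstruction for the \emph{carr\'e du champ} along the \emph{heat flow}, whereas a \emph{nonlinear flow} with a well chosen exponent goes up to the Sobolev exponent. See also \cite{De}, and \cite{GS,BVV} for the elliptic form of the computation. In our problem the evolution is prescribed. We shall therefore use the nonlinear flow only as an auxiliary variation, at a frozen time, and only near points where $u$ is almost maximal.

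\section{Flows and universal bounds}\label{Sec:Flows}

With
\[
v:=u^m\,,\quad q:=\frac pm\quad\mbox{and}\quad f:=\Delta v+v^q\,,
\]
Equation~\eqref{Eqn} reads $u_t=f$. The energy $\int\big(\frac12|\nabla v|^2-\frac1{q+1}\,v^{q+1}\big)$ formally decreases at the rate $m\int\e$, where
\[
\e:=u^{m-1}\,u_t^2=v^{1-\frac1m}\,f^2
\]
is the \emph{dissipation}. The rigidity method consists in differentiating the energy along another flow, of the form $v_\tau=v^\alpha\,(\Delta v+\mathrm{const}\,|\nabla v|^2/v)$. If $\alpha$ is admissible, this bounds $\int v^{2q+\alpha}$ by $\int v^\alpha f^2$, up to boundary terms. The heat flow corresponds to $\alpha=0$ and requires $q+1<2^\#$. Values of $\alpha$ close to $-2\,q/(d+2)$, that is, $\beta$ close to $(d+2)/(d+2-q)$ in the notation of \cite{DEL}, are admissible for any $q<p_S$. The difficulty is that~\eqref{Eqn} controls $\iint v^\alpha f^2$ only for $\alpha=1-1/m$.

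We get around this in two steps. First we let $\alpha$ depend on $v$. The resulting inequality is not scale invariant, but it shows that any peak of $u$ dissipates a definite amount of energy at its own scale. Then we count the peaks and recover a scale invariant estimate of weak type,
\[
|\{u\ge\lambda\}|\le C\,\lambda^{-(2p+m-1)}\iint\e\,,
\]
which is enough to close the local energy estimates, as in \cite{BV}.

Before stating the results, let us review what is known.

\smallskip\noindent$\bullet$ If $m=1$ and $M=\R^d$, the results below follow from \cite{Q} and from the rescaling method of P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet \cite{PQS}. In that case we only give another proof. See \cite{QS} for background.

\smallskip\noindent$\bullet$ If $m>1$ and $M=\R^d$, all nontrivial solutions blow up when $p<m+2/d$: see \cite{SGKM}. Universal bounds are proved in \cite{AS}, in the whole subcritical range for radial solutions and under a further restriction on $p$ for nonradial ones.

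\smallskip\noindent$\bullet$ If $m=1$ and $\Ric\ge0$, D.~Castorina, G.~Catino and C.~Mantegazza \cite{CCM} proved the Liouville property for $p<p_S$ and $d\ge5$, for bounded solutions which are monotone in time.

\medskip By a \emph{solution} we mean a nonnegative continuous function which solves~\eqref{Eqn} in the sense of distributions and is smooth where it is positive. The usual continuous weak solutions have this last property by parabolic regularity \cite{LSU}. No condition is imposed at infinity.

\begin{thm}\label{Thm:Main}
Assume~\eqref{Range}. There is a constant $C=C(d,m,p)$ with the following property. If $\Ric\ge-K g$ for some $K\ge0$ and $u$ is a solution of~\eqref{Eqn} in $B(x_0,R)\times(0,T)$, then
\[
u(x_0,t)\le C\Big(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}+\big(K+R^{-2}\big)^{\frac1{p-m}}\Big)\quad\forall\,t\in(0,T)\,.
\]
\end{thm}

Taking $K=0$, letting $R\to\infty$ and translating in time, we obtain the following result.

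\begin{cor}\label{Cor:Liouville}
Assume~\eqref{Range} and $\Ric\ge0$. Any solution of~\eqref{Eqn} on $M\times(T_-,T_+)$, with $-\infty\le T_-<T_+\le\infty$, satisfies
\[
u(x,t)\le C(d,m,p)\Big((t-T_-)^{-\frac1{p-1}}+(T_+-t)^{-\frac1{p-1}}\Big)\,.
\]
In particular, blow-up is of type~I, and the only solution on $M\times\R$ is $u=0$.
\end{cor}

Because of the stationary solutions, both estimates are false on $\R^d$ for any $p\ge m\,p_S$. We also have an estimate up to the boundary, with no convexity assumption.

\begin{thm}\label{Thm:Dirichlet}
Let $1\le m<p<m\,p_S$ and let $\Omega\subset\R^d$ be a smooth bounded domain. There is a constant $C=C(\Omega,m,p)$ such that any solution $u\in C(\overline\Omega\times(0,T))$ of~\eqref{Eqn} which vanishes on $\partial\Omega\times(0,T)$ satisfies
\[
u(x,t)\le C\Big(1+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\Big)\quad\forall\,(x,t)\in\Omega\times(0,T)\,.
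\]
\end{thm}

Theorem~\ref{Thm:Main} is proved in Sections~\ref{Sec:Gamma}--\ref{Sec:Proof} and Theorem~\ref{Thm:Dirichlet} in Section~\ref{Sec:Dirichlet}.

\section{The \emph{carr\'e du champ} with a variable exponent}\label{Sec:Gamma}

From now on we assume~\eqref{Range} and fix a real number $n$ such that
\begin{equation}\label{n}
n\ge d\,,\quad n>2\quad\mbox{and}\quad1<q<\frac{n+2}{n-2}\,.
\end{equation}
One can take $n=d$ if $d\ge3$. Unless otherwise stated, $c$ and $C$ denote positive constants which depend only on $d$, $m$ and $p$. Integrals are taken with respect to the Riemannian measure, or its product with $dt$, and $|E|$ is the measure of $E$.

Let $\psi>0$ and $\sigma$ be smooth functions on $(0,\infty)$, and define $\alpha(v):=v\,\psi'(v)/\psi(v)$ and $\kappa:=\sigma-\alpha/2$. To any smooth positive function $v$ on an open subset of $M$ we associate $f=\Delta v+v^q$ and
\[
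G:=\frac{|\nabla v|^2}v\,,\quad\Theta:=\Big|\nabla^2v-\kappa\,\frac{\nabla v\otimes\nabla v}v\Big|^2-\frac1n\,(\Delta v-\kappa\,G)^2\,,
\]
\[
X:=\psi\,\Big(\nabla^2v\,\nabla v-\big(\Delta v+\sigma\,G+\tfrac{n-1}n\,v^q\big)\nabla v\Big)\,,
\]
where $\psi$, $\sigma$ and $\kappa$ are evaluated at $v$. Notice that $\Theta\ge0$ because $n\ge d$. For constant $\alpha$ and $\sigma$, the next identity is the computation of \cite{GS,BVV,DEL}.

\begin{lemma}\label{Lem:Identity}
With the above notation, we have
\begin{multline*}
\frac{\dv X}\psi=\Theta+\big(\mathsf A(\alpha,\sigma)-v\,\sigma'\big)\,G^2+\mathsf B(\sigma)\,v^q\,G+\Ric(\nabla v,\nabla v)\\
-\frac fn\Big((n-1)\,\Delta v+\big((n+2)\,\sigma+(n-1)\,\alpha\big)\,G\Big)\,,
\end{multline*}
where
\[
\mathsf A(\alpha,\sigma):=\sigma\,(1-\alpha)-\frac{n-1}n\Big(\sigma-\frac\alpha2\Big)^2\quad\mbox{and}\quad\mathsf B(\sigma):=\frac{(n+2)\,\sigma-(n-1)\,q}n\,.
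\]
\end{lemma}

\begin{proof}
Let $L=\Delta v$ and $P=\nabla^2v(\nabla v,\nabla v)/v$. Using Bochner's formula in the first line, we get
\begin{align*}
\dv\big(\psi\,(\nabla^2v\,\nabla v-L\,\nabla v)\big)&=\psi\,\big(|\nabla^2v|^2-L^2+\Ric(\nabla v,\nabla v)+\alpha\,(P-L\,G)\big)\,,\\
\dv(\psi\,\sigma\,G\,\nabla v)&=\psi\,\big(\sigma\,(2\,P+L\,G)+(\sigma\,(\alpha-1)+v\,\sigma')\,G^2\big)\,,\\
\dv(\psi\,v^q\,\nabla v)&=\psi\,\big(v^q\,L+(q+\alpha)\,v^q\,G\big)\,.
\end{align*}
On the other hand,
\[
|\nabla^2v|^2-2\,\kappa\,P=\Theta+\tfrac1n\,L^2-\tfrac{2\,\kappa}n\,L\,G-\tfrac{n-1}n\,\kappa^2\,G^2\,.
\]
Hence the difference of the first two lines, divided by $\psi$, is
\[
\Theta-\tfrac{n-1}n\,L^2-\tfrac{(n+2)\,\sigma+(n-1)\,\alpha}n\,L\,G+(\mathsf A-v\,\sigma')\,G^2+\Ric(\nabla v,\nabla v)\,.
\]
We conclude by writing $L^2=f\,L-v^q\,L$ and $L\,G=f\,G-v^q\,G$, and by subtracting $\frac{n-1}n$ times the third line.
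\end{proof}

If $\alpha=0$, then $\mathsf A$ and $\mathsf B$ can both be positive only if $q<n\,(n+2)/(n-1)^2$. This is~\eqref{BE} when $m=1$ and $n=d$. However, the sign of $\mathsf B$ matters only for large values of $v$, and the set $\{\mathsf A>0\}$ is convex. We can therefore move inside this set, from an exponent adapted to the dissipation to the exponent of the nonlinear flow.

\begin{prop}\label{Prop:Elliptic}
Let $b:=(1-1/m)_+$. There is an exponent $s>\frac n2\,(q-1)$ such that, if $\Ric\ge-g$ and $v$ is smooth and positive in $B=B(x,1)$, then
\[
\int_{B(x,1/2)}v^s\le C\int_Bv^b\,(\Delta v+v^q)^2+C\,|B|\,.
\]
\end{prop}

\begin{proof}
\emph{Choice of the flow.} For $q<q_1<\frac{n+2}{n-2}$, let
\[
a:=-\frac{2\,q_1}{n+2}\,,\quad\sigma_1:=\frac{(n-1)\,q_1}{n+2}\,,\quad s:=2\,q+a\,.
\]
Then $\mathsf B(\sigma_1)>0$ and $\mathsf A(a,\sigma_1)=\sigma_1\big(1-\frac{n-2}{n+2}\,q_1\big)>0$. As $q_1\to q$,
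\[
(n+2)\,\big(2\,s-n\,(q-1)\big)\to n\,\big(n+2-(n-2)\,q\big)+4\,q>0\,,
\]
so that we can fix $q_1$ with $s>\frac n2\,(q-1)$. Since $0\le b<1$, we also have $\mathsf A(b,\frac12)=\frac{1-b}2-\frac{n-1}{4\,n}\,(1-b)^2>0$. The function
\[
\mathsf A(\alpha,\sigma)=\sigma-\tfrac1n\big((n-1)\,\sigma^2+\sigma\,\alpha+\tfrac{n-1}4\,\alpha^2\big)
\]
is concave because $n>2$. Hence it is positive on the segment which joins $(b,\frac12)$ to $(a,\sigma_1)$.

Take a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and define
\[
(\alpha,\sigma)(v):=(b,\tfrac12)+\chi(\delta\log v)\,\big(a-b,\sigma_1-\tfrac12\big)\,,\quad\psi(v):=\exp\int_1^v\alpha(y)\,\frac{dy}y\,.
\]
Since $|v\,\sigma'|\le C\,\delta$, we can fix $\delta>0$ and $c_0\in(0,1)$ such that $\mathsf A-v\,\sigma'\ge2\,c_0$ for any $v>0$, and $\mathsf B\ge c_0$ for $v\ge e^{1/\delta}$. We notice that
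\begin{equation}\label{psi}
\psi(v)\le v^b\quad\forall\,v>0\quad\mbox{and}\quad\psi(v)\ge v^a\quad\forall\,v\ge1\,.
\end{equation}
If $v\le e^{1/\delta}$, then $\psi\le C$ and $|\mathsf B-c_0|\,v^q\,G\le c_0\,G^2+C$. By Lemma~\ref{Lem:Identity}, we get at any point that
\begin{equation}\label{Pointwise}
c_0\,\psi\,(\Theta+G^2+v^q\,G)\le\dv X+C+C\,\psi\,\big(v\,G+|f|\,(|f|+v^q+G)\big)\,.
\end{equation}
It follows from the definition of $\Theta$ that $|X|\le C\,\psi\,|\nabla v|\,(\sqrt\Theta+G+v^q+|f|)$.

\step{First estimate.} Let $\eta:B\to[0,1]$ be a Lipschitz function with compact support, such that $\eta=1$ on $B(x,1/2)$ and $|\nabla\eta|\le3$. With $k:=4+6/(q-1)$, let
\[
I:=\int\eta^k\,\psi\,(\Theta+G^2+v^q\,G)\,,\quad J:=\int\eta^k\,\psi\,v^{2q}\,,\quad W:=\int\eta^{k-4}\,\psi\,v^2\,,
\]
and $F:=\int_Bv^b f^2+|B|$. Since $|\nabla v|^2=v\,G$, two applications of Young's inequality give
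\begin{equation}\label{Young}
\eta^{k-1}\,|\nabla v|\,U\le\eps\,\eta^k\,(U^2+G^2)+C_\eps\,\eta^{k-4}\,v^2\quad\forall\,U\ge0\,,\;\eps>0\,.
\end{equation}
We multiply~\eqref{Pointwise} by $\eta^k$, integrate by parts and apply~\eqref{Young} to $X\cdot\nabla\eta^k$. Using~\eqref{psi} and Young's inequality for the other terms, we find that
\[
I\le\eps\,(I+J)+C_\eps\,(F+W)\quad\forall\,\eps>0\,.
\]

\step{Second estimate.} From $v^{2q}=v^q\,(f-\Delta v)$ and~\eqref{Young}, we deduce that
\[
J=\int\eta^k\,\psi\,v^q\,\big(f+(q+\alpha)\,G\big)+\int\psi\,v^q\,\nabla v\cdot\nabla\eta^k\le\frac J2+C\,(I+F+W)\,.
\]
Together with the first estimate, this shows that $J\le C\,(F+W)$.

\step{Conclusion of the proof.} Where $\eps\,\eta^4\,v^{2q-2}\ge1$, the integrand of $W$ is at most $\eps$ times that of $J$. Elsewhere it is at most $\eta^{k-4}\,v^{2+b}\le C_\eps$, by our choice of $k$. Hence $W\le\eps\,J+C_\eps\,|B|$, and $J\le C\,F$. By~\eqref{psi}, we have $v^s\le1+\psi\,v^{2q}$, and the result follows.
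\end{proof}

\section{Large values and dissipation}\label{Sec:Dissipation}

Let us define the exponents
\[
\gamma:=\max\Big\{\frac2{p-m},\frac1{p-1}\Big\}\,,\quad\gamma_1:=\frac{p-m}2\,\gamma\ge1\,,\quad\gamma_2:=(p-1)\,\gamma\ge1\,,
\]
and, for $z=(x,t)$, the cylinders
\[
Q_r(z):=B(x,r^{\gamma_1})\times(t-r^{\gamma_2},t+r^{\gamma_2})\,.
\]
These are the balls of the distance $\max\{\operatorname{dist}(x,x')^{1/\gamma_1},|t-t'|^{1/\gamma_2}\}$, which is the one we use on $M\times\R$. If $u$ solves~\eqref{Eqn} in $Q_r(z)$, then
\begin{equation}\label{Scaling}
\tilde u(y,\tau):=r^\gamma\,u(y,t+r^{\gamma_2}\,\tau)
\end{equation}
solves~\eqref{Eqn} in a unit cylinder for the metric $r^{-2\gamma_1}g$. The dissipation is multiplied by $r^{\gamma S}$, where
\[
S:=2\,p+m-1\,.
\]
In this section and in the next one we assume that $\Ric\ge-g$. This condition is preserved by~\eqref{Scaling} if $r\le1$.

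We need two consequences of the curvature bound. By the Bishop--Gromov inequality,
\begin{equation}\label{Volume}
|Q_r(z)|\le C\,(r/\rho)^N\,|Q_\rho(z)|\quad\mbox{if}\quad0<\rho\le r\le2\,,\quad\mbox{with}\quad N:=n\,\gamma_1+\gamma_2\,.
\end{equation}
According to \cite[Theorem~3.1]{SC}, with $B=B(x,1)$,
\begin{equation}\label{Sobolev}
\Big(\frac1{|B|}\int_B|w|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\le\frac C{|B|}\int_B\big(|\nabla w|^2+w^2\big)\quad\forall\,w\in\mathrm H^1_0(B)\,.
\end{equation}
Finally, the upper bound on $q$ in~\eqref{n} amounts to
\begin{equation}\label{Subcritical}
\gamma\,S-N=\gamma\,\big(p+m-\tfrac n2\,(p-m)\big)>0\,.
\end{equation}

The first lemma is a standard application of De~Giorgi's iteration.

\begin{lemma}\label{Lem:DeGiorgi}
For any $A\ge1$ there is a constant $c_A>0$, depending only on $A$, $d$, $m$ and $p$, with the following property. If $u$ is smooth, $0<u\le A$ and $u_t\le\Delta u^m+u^p$ in $Q_1=Q_1(z)$, and if $u(z)\ge1$, then
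\[
\big|\{u>\tfrac12\}\cap Q_1\big|\ge c_A\,|Q_1|\,.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $A$. We normalize the measure so that $|B(x,1)|=1$. For $j\ge0$, let $r_j=\frac12+2^{-j-1}$, $k_j=\frac34-2^{-j-2}$ and $Y_j=|\{u>k_j\}\cap Q_{r_j}|$. Take a cut-off function $\eta$ with compact support in $Q_{r_j}$, equal to $1$ on $Q_{r_{j+1}}$, such that $|\nabla\eta|+|\eta_t|\le C\,2^j$, and set $w=\eta\,(u-k_j)_+$. On the support of $w$ we have $c\le m\,u^{m-1}\le C$. Testing the inequality with $\eta\,w$ therefore gives
\[
\sup_t\int w^2+\iint|\nabla w|^2\le C\,4^j\,Y_j\,.
\]
By H\"older's inequality and~\eqref{Sobolev}, $\iint w^{2+4/n}\le C\,(4^j\,Y_j)^{1+2/n}$. Hence $Y_{j+1}\le C^{j+1}\,Y_j^{1+2/n}$. If $Y_0$ were small enough, we would have $Y_j\to0$ and $u\le\frac34$ in $Q_{1/2}$, a contradiction.
\end{proof}

Next we show that a peak cannot be almost stationary. This is where the nonlinear flow is used.

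\begin{prop}\label{Prop:Peak}
There is a constant $\lambda_0=\lambda_0(d,m,p)>1$ such that, if $u$ is a smooth positive solution of~\eqref{Eqn} in $Q_1=Q_1(z)$ with $u(z)=\lambda_0$ and $u\le2^\gamma\,\lambda_0$, then
\[
\iint_{Q_1}\e\ge c\,|Q_1|\,.
\]
\end{prop}

\begin{proof}
Let $z=(x,t)$, $\lambda_0\ge2^\gamma$ and $\rho=\lambda_0^{-1/\gamma}\le\frac12$. By Lemma~\ref{Lem:DeGiorgi} with $A=2^\gamma$, applied at the scale $\rho$, and by~\eqref{Volume},
\[
\iint_{Q_\rho(z)}v^s\ge c\,\lambda_0^{ms}\,\rho^N\,|Q_1|\,.
\]
On the other hand, we can integrate the inequality of Proposition~\ref{Prop:Elliptic} over the time interval $(t-\rho^{\gamma_2},t+\rho^{\gamma_2})$ to get
\[
\iint_{Q_\rho(z)}v^s\le C\iint_{Q_1}u^{(m-1)_+}\,u_t^2+C\,\rho^{\gamma_2}\,|Q_1|\,.
\]
These constants do not depend on $\lambda_0$, and
\[
\lambda_0^{ms}\,\rho^{N-\gamma_2}=\lambda_0^{m\,(s-\frac n2(q-1))}\to\infty\quad\mbox{as}\quad\lambda_0\to\infty\,.
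\]
We can thus fix $\lambda_0$ such that $\iint_{Q_1}u^{(m-1)_+}\,u_t^2\ge c\,|Q_1|$. This is the result if $m\ge1$. If $m<1$, we observe that $u_t^2\le(2^\gamma\lambda_0)^{1-m}\,\e$ in $Q_1$.
\end{proof}

The upper bound on $u$ can be removed by the doubling argument of \cite{PQS}. This argument may lead us to a much higher and narrower peak. By~\eqref{Subcritical}, such a peak dissipates even more.

\begin{prop}\label{Prop:Weak}
Let $u$ be a smooth positive solution of~\eqref{Eqn} in a neighborhood of the closure of $Q_2$, where $Q_r=Q_r(z_0)$.
\begin{enumerate}
\item[(i)] If $\rho\le\frac12$, $Q_{2\rho}(z)\subset Q_2$ and $u(z)\ge\lambda_0\,\rho^{-\gamma}$, then
\[
\iint_{Q_{2\rho}(z)}\e\ge c\,\rho^{-\gamma S}\,|Q_{2\rho}(z)|\,.
\]
\item[(ii)] If $1\le r<r+h\le2$ and $\lambda\ge\lambda_0\,(2/h)^\gamma$, then
\[
|\{u\ge\lambda\}\cap Q_r|\le C\,\lambda^{-S}\iint_{Q_{r+h}}\e\,.
\]
\end{enumerate}
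\end{prop}

\begin{proof}
(i) Starting from $\zeta_0=z$, we define points $\zeta_j$ and radii $\rho_j:=(\lambda_0/u(\zeta_j))^{1/\gamma}$ as follows. If there is a point of $Q_{\rho_j}(\zeta_j)$ at which $u>2^\gamma\,u(\zeta_j)$, we call it $\zeta_{j+1}$. Otherwise we stop. Since $\rho_j\le2^{-j}\rho$, all cylinders $Q_{\rho_j}(\zeta_j)$ are contained in $Q_{2\rho}(z)$. As $u$ is bounded on $Q_2$, the process stops at some point $\zeta_*$, with a radius $\rho_*\le\rho$.

By Proposition~\ref{Prop:Peak} at the scale $\rho_*$ and by~\eqref{Volume}, we have
\[
\iint_{Q_{\rho_*}(\zeta_*)}\e\ge c\,\rho_*^{-\gamma S}\,|Q_{\rho_*}(\zeta_*)|\ge c\,\rho_*^{N-\gamma S}\,\rho^{-N}\,|Q_{4\rho}(\zeta_*)|\,.
\]
We conclude using~\eqref{Subcritical} and $Q_{2\rho}(z)\subset Q_{4\rho}(\zeta_*)$.

(ii) Let $\rho=(\lambda_0/\lambda)^{1/\gamma}\le h/2$. In $\{u\ge\lambda\}\cap Q_r$, choose a maximal family of points $z_i$ at mutual distances at least $4\,\rho$. The cylinders $Q_{4\rho}(z_i)$ cover this set, while the cylinders $Q_{2\rho}(z_i)$ are disjoint and contained in $Q_{r+h}$. The estimate follows from~\eqref{Volume} and~(i) by summing over $i$.
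\end{proof}

\section{The local estimate}\label{Sec:Proof}

We now bound the dissipation from above. The point of the next lemma is that, since $p>1$,
\[
S_1:=p+m+(m-1)_+<S\,.
\]

\begin{lemma}\label{Lem:Energy}
If $u$ is as in Proposition~\ref{Prop:Weak} and $1\le r<r+h\le2$, then
\[
\iint_{Q_r}\big(\e+|\nabla v|^2\big)\le\frac C{h^4}\iint_{Q_{r+h}}\big(1+u^{S_1}\big)\,.
\]
\end{lemma}

\begin{proof}
We use Lipschitz cut-off functions $\eta$ with $|\nabla\eta|+|\eta_t|\le C/h$. If we multiply~\eqref{Eqn} by $\eta^2\,v_t$, we get
\[
m\iint\eta^2\,\e=\iint\Big(\frac{|\nabla v|^2}2-\frac{v^{q+1}}{q+1}\Big)\,(\eta^2)_t-2\iint\eta\,v_t\,\nabla v\cdot\nabla\eta\,.
\]
Since $v_t^2=m^2\,u^{m-1}\,\e$, it follows that
\begin{equation}\label{Energy1}
\iint_{Q_r}\e\le\frac C{h^2}\iint_{Q_{r+h/2}}\big((1+u^{m-1})\,|\nabla v|^2+u^{p+m}\big)\,.
\end{equation}
Now let $\varphi(v):=\int_1^v(1+y^{1-1/m})\,dy$ and $\Phi(u):=\int_0^u\varphi(y^m)\,dy$. We multiply~\eqref{Eqn} by $\eta^2\,\varphi(v)$ and use Young's inequality to obtain
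\[
\frac12\iint\eta^2\,\varphi'(v)\,|\nabla v|^2\le\iint\Big(\Phi(u)\,(\eta^2)_t+\eta^2\,u^p\,\varphi(v)+2\,\frac{\varphi(v)^2}{\varphi'(v)}\,|\nabla\eta|^2\Big)\,.
\]
For $u\le1$, we have $\varphi\le0$ and $\Phi$ is bounded. The function $\varphi^2/\varphi'$ is also bounded there because $1-1/m\ge-2$. This is the only use of the condition $m\ge\frac13$. For $u\ge1$, we have $\varphi\le C\,u^{m+(m-1)_+}$ and $\varphi\le C\,v\,\varphi'$, so that $\Phi$, $u^p\,\varphi$ and $\varphi^2/\varphi'$ are all bounded by $C\,u^{S_1}$. Altogether,
\[
\iint_{Q_{r+h/2}}(1+u^{m-1})\,|\nabla v|^2\le\frac C{h^2}\iint_{Q_{r+h}}\big(1+u^{S_1}\big)\,,
\]
which completes the proof in view of~\eqref{Energy1}.
\end{proof}

\begin{prop}\label{Prop:Smooth}
If $u$ is as in Proposition~\ref{Prop:Weak}, then $u(z_0)\le C$.
\end{prop}

\begin{proof}
Let $D(r):=|Q_2|^{-1}\iint_{Q_r}\e$, and notice that $D(2)$ is finite. Assume that $1\le r<r+2\,h\le2$ and $\Lambda\ge\lambda_0\,(2/h)^\gamma$. By Proposition~\ref{Prop:Weak}~(ii),
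\[
\frac1{|Q_2|}\iint_{Q_{r+h}}u^{S_1}\le\Lambda^{S_1}+C\,D(r+2\,h)\int_\Lambda^\infty\lambda^{S_1-S-1}\,d\lambda\,.
\]
Lemma~\ref{Lem:Energy} then gives
\[
D(r)\le C\,h^{-4}\,\big(\Lambda^{S_1}+\Lambda^{S_1-S}\,D(r+2\,h)\big)\,.
\]
We choose for $\Lambda$ a large multiple of $h^{-\max\{\gamma,\,4/(S-S_1)\}}$ and find that, for some $\nu=\nu(m,p)>0$,
\[
D(r)\le\tfrac12\,D(r')+C\,(r'-r)^{-\nu}\quad\mbox{if}\quad1\le r<r'\le2\,.
\]
By iterating along $r_j=2-(3/4)^{j/\nu}$, we get $D(1)\le C\sum_{j\ge0}(2/3)^j\le C$.

Finally, let us write $u(z_0)=\lambda_0\,\rho^{-\gamma}$. If $\rho\le\frac12$, then Proposition~\ref{Prop:Weak}~(i) and~\eqref{Volume} show that $c\,\rho^{N-\gamma S}\le D(1)\le C$. By~\eqref{Subcritical}, $\rho$ is bounded from below.
\end{proof}

It remains to deal with solutions which vanish somewhere. The approximation is classical, and we only need it in a one-sided form.

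\begin{lemma}\label{Lem:Approx}
If $u$ is a solution of~\eqref{Eqn} in $Q_3(z_0)$, then there is a smooth positive solution $\bar u\ge u$ in $Q_{9/4}(z_0)$.
\end{lemma}

\begin{proof}
Choose a smooth connected open set $\omega$ and $t_1<t_2$ such that $Q_{5/2}\subset\mathcal Q:=\omega\times(t_1,t_2)\Subset Q_3$. Let $\ell:=4^\gamma+2+2\sup_{\mathcal Q}u$. Let $\mathsf g$ be a bounded Lipschitz function on $[0,\infty)$, smooth on $(0,\infty)$, such that $0\le\mathsf g(y)\le y^p$, and $\mathsf g(y)=y^p$ if $y\le\ell$. For $\eps\in(0,1)$, we solve
\[
\partial_tu_\eps=\Delta u_\eps^m+\mathsf g(u_\eps)\quad\mbox{in }\mathcal Q\,,\quad u_\eps=u+\eps\quad\mbox{on the parabolic boundary}\,.
\]
The Maximum Principle gives $\eps\le u_\eps\le\ell+(t_2-t_1)\sup\mathsf g$. The problem is therefore uniformly parabolic, and it has a solution which is smooth in $\mathcal Q$ and continuous on $\overline{\mathcal Q}$: see \cite{LSU}. We have $u_\eps>u$. Indeed, near a first contact point both functions would be positive and smooth, which contradicts the strong Maximum Principle.

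We claim that $u_\eps\to u$ in measure. Let $\phi>0$ be a first Dirichlet eigenfunction of $\omega$, with $-\Delta\phi=\mu\,\phi$. If $\partial\omega=\emptyset$, we take $\phi=1$. Let $H$ be smooth and convex, with $H=0$ near $0$ and $H'=1$ on $[\delta,\infty)$. Then
\[
\Delta H(\phi)\le H''(\phi)\,|\nabla\phi|^2\quad\mbox{and}\quad\int_\omega H''(\phi)\,|\nabla\phi|^2\le\mu\int_\omega\phi\,.
\]
We test the difference of the two equations with $H(\phi)$ and let $\delta\to0$. Since $u_\eps^m-u^m\to0$ uniformly on $\partial\omega\times[t_1,t_2]$, the function $y(t):=\int_\omega(u_\eps-u)\,\phi$ satisfies
\[
y(t)\le o(1)+\operatorname{Lip}(\mathsf g)\int_{t_1}^ty\quad\mbox{as}\quad\eps\to0\,.
\]
The claim follows from Gr\"onwall's lemma.

Assume that $u_\eps(z)\ge\ell$ for some $z\in Q_{9/4}$. By Lemma~\ref{Lem:DeGiorgi} at the scale $\ell^{-1/\gamma}\le\frac14$, the measure of $\{u_\eps>\ell/2\}$ has a positive lower bound independent of $\eps$. As $u_\eps-u\ge1$ on this set, this is impossible for small $\eps$. Hence $u_\eps$ solves~\eqref{Eqn} in $Q_{9/4}$, and we take $\bar u=u_\eps$.
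\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $r$ be the largest number such that
\[
(3\,r)^{\gamma_1}\le R\,,\quad(3\,r)^{\gamma_2}\le\min\{t,T-t\}\quad\mbox{and}\quad K\,r^{2\gamma_1}\le1\,.
\]
After the rescaling~\eqref{Scaling}, we have a solution in $Q_3$ on a manifold with $\Ric\ge-g$. Lemma~\ref{Lem:Approx} and Proposition~\ref{Prop:Smooth} show that $u(x_0,t)\le C\,r^{-\gamma}$. This is the desired estimate, because $\gamma/\gamma_1=2/(p-m)$ and $\gamma/\gamma_2=1/(p-1)$.
\end{proof}

\section{The Dirichlet problem}\label{Sec:Dirichlet}

In this section $M=\R^d$ and $m\ge1$, so that $\gamma_1=1$, and constants may depend on $\Omega$. Let us say that $u$ is \emph{admissible} in a cylinder $Q$ if, for some $r$, $\eps\in(0,1]$ and with $\Omega_r:=r^{-1}\,\Omega$, the following two conditions hold:
\begin{itemize}
\item[$\bullet$] in $Q\cap(\Omega_r\times\R)$, $u\ge\eps$ is a solution of~\eqref{Eqn}, smooth up to $\partial\Omega_r$;
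\item[$\bullet$] in the rest of $Q$, $u=\eps$.
\end{itemize}
This class is preserved by the rescalings~\eqref{Scaling} with a factor at most $1$.

Lemma~\ref{Lem:DeGiorgi} holds for admissible functions, and for the corresponding subsolutions, if $\eps\le\frac12$. Indeed the test functions then vanish on $\partial\Omega_r$. Lemma~\ref{Lem:Energy} also holds. In its proof we have $v_t=0$ on $\partial\Omega_r$, and we now take $\varphi(v)=\int_{\eps^m}^v(1+y^{1-1/m})\,dy$, which vanishes on $\partial\Omega_r$ and is bounded by $2$ when $v\le1$. Only Proposition~\ref{Prop:Peak} requires a new argument. As the geometry is fixed, we can use compactness, in the manner of Y.~Giga \cite{Gi}.

\begin{prop}\label{Prop:PeakBoundary}
There is a constant $\lambda_0>1$ such that, if $u$ is admissible in $Q_1(z)$, $u(z)=\lambda_0$ and $u\le2^\gamma\,\lambda_0$, then $\iint_{Q_1(z)}\e\ge1$.
\end{prop}

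\begin{proof}
Assume that the statement fails with $\lambda_0=j$, for every integer $j\ge2$. We rescale by $j^{-1/\gamma}$ and move $z$ to the origin. This gives functions $u_j\le2^\gamma$ on $Q_{j^{1/\gamma}}(0)$, with $u_j(0)=1$ and with boundary values at most $1/j$. By~\eqref{Subcritical} and $n\ge d$, their total dissipation is at most $j^{-(\gamma S-N)/\gamma}$, which tends to $0$. Up to a subsequence, the dilated domains converge locally to a set $\Omega_\infty$ which is either $\R^d$ or an open half-space.

Let $v_j=u_j^m$. Since $m\ge1$, we know that $\partial_tv_j\to0$ in $\mathrm L^2_{\rm loc}(\R^{d+1})$. By Lemma~\ref{Lem:Energy}, $\nabla v_j$ is bounded in the same space. A subsequence therefore converges a.e., and weakly in $\mathrm H^1_{\rm loc}$, to a bounded function $v\ge0$ which does not depend on $t$. This function vanishes outside $\Omega_\infty$ and solves $\Delta v+v^q=0$ in $\Omega_\infty$. By elliptic regularity, it is a classical solution with zero boundary values.

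Lemma~\ref{Lem:DeGiorgi} shows that $v\not\equiv0$, so that $v>0$ in $\Omega_\infty$. However, for $1<q<p_S$, this equation has no positive classical solution in $\R^d$, nor in a half-space with the Dirichlet condition: see \cite{GS,GS2} and \cite[Section~8]{QS}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Dirichlet}]
The proofs of Propositions~\ref{Prop:Weak} and~\ref{Prop:Smooth} use the equation only through scaling, Proposition~\ref{Prop:Peak} and Lemma~\ref{Lem:Energy}. They therefore apply to admissible functions.

Fix $t\in(0,T)$ and define $r$ by $(3\,r)^{\gamma_2}=\min\{1,t,T-t\}$. After the rescaling~\eqref{Scaling}, we construct $u_\eps$ as in the proof of Lemma~\ref{Lem:Approx}, with $\omega=\Omega_r$ and $t_2=-t_1=(5/2)^{\gamma_2}$. Its lateral boundary value is the constant $\eps$, so that it is smooth up to $\partial\Omega_r$ after the initial time. We extend it by $\eps$ outside $\Omega_r$. The same proof shows that $u_\eps\ge u$ and that, for any $x\in\Omega_r$, $u_\eps$ is admissible in $Q_{9/4}(x,0)$ if $\eps$ is small. Hence $u_\eps(x,0)\le C$. In the original variables, this means that $u(\cdot,t)\le C\,r^{-\gamma}$.
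\end{proof}

\section*{Concluding remarks and open problems}

The counter-example of \cite{DEL} shows that the heat flow loses its monotonicity property above $2^\#$. The \emph{a priori} estimates that one would like to deduce from it nevertheless persist up to the Sobolev exponent. Subcriticality is used twice: to find an admissible nonlinear flow in Proposition~\ref{Prop:Elliptic}, and to compare scales in~\eqref{Subcritical}. The constant of Theorem~\ref{Thm:Main} is constructive, although far from optimal. The constant of Theorem~\ref{Thm:Dirichlet} is not constructive.

Several questions are left open. We have not treated $m<\frac13$, which can occur only if $d\le3$, nor the Dirichlet problem for $m<1$. A type~I bound does not imply that blow-up is asymptotically self-similar, and such a result may require a substitute for the energy of \cite{GK}. Finally, both uses of subcriticality fail at $p=m\,p_S$. The stationary problem at the critical exponent on manifolds with $\Ric\ge0$ is studied in \cite{Rig}, but our method gives no information on the other solutions defined for all times.

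\begin{thebibliography}{99}\small

\bibitem{AS} K.~Ammar and Ph.~Souplet, \emph{Liouville-type theorems and universal bounds for nonnegative solutions of the porous medium equation with source}, Discrete Contin. Dyn. Syst. 26 (2010), 665--689.

\bibitem{BE} D.~Bakry and M.~\'Emery, \emph{In\'egalit\'es de Sobolev pour un semi-groupe sym\'etrique}, C. R. Acad. Sci. Paris S\'er.~I 301 (1985), 411--413.

\bibitem{BV} M.-F.~Bidaut-V\'eron, \emph{Initial blow-up for the solutions of a semilinear parabolic equation with source term}, in \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, Paris, 1998, 189--198.

\bibitem{BVV} M.-F.~Bidaut-V\'eron and L.~V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.

\bibitem{CCM} D.~Castorina, G.~Catino and C.~Mantegazza, \emph{A triviality result for semilinear parabolic equations}, Math. Eng. 4 (2022).

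\bibitem{De} J.~Demange, \emph{Improved Gagliardo--Nirenberg--Sobolev inequalities on manifolds with positive curvature}, J. Funct. Anal. 254 (2008), 593--611.

\bibitem{DEL} J.~Dolbeault, M.J.~Esteban and M.~Loss, \emph{Interpolation inequalities on the sphere: linear vs. nonlinear flows}, Ann. Fac. Sci. Toulouse Math. 26 (2017), 351--379; arXiv:1509.09099.

\bibitem{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GS2} B.~Gidas and J.~Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{Gi} Y.~Giga, \emph{A bound for global solutions of semilinear heat equations}, Comm. Math. Phys. 103 (1986), 415--421.

\bibitem{GK} Y.~Giga and R.V.~Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987), 1--40.

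\bibitem{LSU} O.A.~Lady\v zenskaja, V.A.~Solonnikov and N.N.~Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., Providence, 1968.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems}, Part~I, Duke Math. J. 139 (2007), 555--579; Part~II, Indiana Univ. Math. J. 56 (2007), 879--908.

\bibitem{Q} P.~Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{QS} P.~Quittner and Ph.~Souplet, \emph{Superlinear parabolic problems}, second edition, Birkh\"auser, Cham, 2019.

\bibitem{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem{SGKM} A.A.~Samarskii, V.A.~Galaktionov, S.P.~Kurdyumov and A.P.~Mikhailov, \emph{Blow-up in quasilinear parabolic equations}, de Gruyter, Berlin, 1995.

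\bibitem{So} Ph.~Souplet, \emph{An optimal Liouville-type theorem for radial entire solutions of the porous medium equation with source}, J. Differential Equations 246 (2009), 3980--4005.

\bibitem{Rig} \emph{Rigidity for the critical $p$-Laplace equation on Riemannian manifolds}, preprint (2026), arXiv:2612.13249.

\end{thebibliography}

\end{document}
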